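# A short proof of a stronger bound for Heilbronn's triangle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $n$ points in the unit square contain a triangle of area $O(n^{-7/6}(\log n)^{2/3})$. The proof is self-contained and uses only elementary integration. It estimates one positive semidefinite quadratic form whose off-diagonal terms are all nonpositive.

## 1. Introduction

Let $\Delta(n)$ be the least number such that any $n$ points in $[0,1]^2$ include three spanning a possibly degenerate triangle of area at most $\Delta(n)$. We write $X\lesssim Y$ if $X\le CY$ for an absolute constant $C$.

### Previous results

After work of Roth and Schmidt (see [5]), Komlós, Pintz and Szemerédi [4] proved $\Delta(n)\le n^{-8/7+o(1)}$. The main theorem of Cohen, Pohoata and Zakharov [1] is
$$\Delta(n)\le n^{-8/7-1/2000}\qquad\text{for all sufficiently large } n. \tag{1}$$
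Their proof combines the high–low method, decompositions into regular subsets, and the radial projection theorem of Orponen, Shmerkin and Wang, which rests on discretized sum-product theory.

In [2], the same authors proved $\Delta(n)\le n^{-7/6+o(1)}$. This is the best bound, and the conceptually simplest route to (1), that I know. They reduce the problem to one about lines with marked points. They solve that problem using the high–low inequality, uniformization and rescaling in a phase space, and an analysis of Lipschitz branching functions that locates suitable scales. My account of the literature other than [1] is from memory, as I could not run a search.

### What is new

**Theorem 1.** For $n\ge3$, we have $\Delta(n)\lesssim n^{-7/6}(\log n)^{2/3}$.

Since $7/6-8/7=1/42>1/2000$, this implies (1) at full strength. It also replaces the factor $n^{o(1)}$ in [2] by a power of a logarithm. We deduce it from the following statement, in which the line $y=\ell_i(x)$ carries the marked point $(x_i,\ell_i(x_i))$.

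**Theorem 2.** Let $0<\delta\le1/2$ and $x_1,\dots,x_N\in[0,1]$. Let $\ell_1,\dots,\ell_N$ be affine functions with slopes in $[-1,1]$ and with $\ell_i(x_i)\in[0,1]$. Suppose that
$$|\ell_i(x_i)-\ell_j(x_i)|\ge5\delta\qquad\text{for all } i\ne j. \tag{2}$$
Then $N\lesssim\delta^{-3/2}\log(1/\delta)$.

The main novelty is the proof. We give the $i$-th line the weight $|x-x_i|^{-1/2}$, and let points on the same vertical line interact through an explicit positive definite kernel. With these choices, *two lines that avoid each other's marked points have nonpositive total interaction* (Lemma 4). The energy of the whole configuration is therefore at most its diagonal part, and this gives Theorem 2.

This exact sign replaces the multiscale arguments of [1] and [2]. We need no high–low inequality, projection theorem, regularization of the point set, or induction on scales.

### Credit for ideas

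Theorem 2 with the bound $\delta^{-3/2-o(1)}$, and the reduction in Section 4, are from [2]. The use of $L^2$ methods on strips goes back to Roth. Bounding a configuration by a positive definite kernel that is nonpositive off the diagonal is Delsarte's method [3]. The kernel $k$ below is, up to a constant, the covariance of fractional Gaussian noise with Hurst index $1/4$. Identity (4) is a classical fact about elliptic integrals. The exponents were suggested by the positivity of the operators $|p|^a|q|^b+|q|^b|p|^a$, studied by Lieb and by Chen and Siedentop. None of these results is assumed below.

## 2. Two lemmas about one kernel

Fix $0<\delta\le 1/2$ and define
$$k(y)=\sqrt{|y+\delta|}+\sqrt{|y-\delta|}-2\sqrt{|y|}.$$
Subadditivity and concavity of the square root give, respectively,
$$|k(y)|\le2\sqrt\delta\quad\text{for all }y,\qquad\qquad k(y)\le0\quad\text{for }|y|\ge\delta. \tag{3}$$

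**Lemma 3 (positivity).** For a finite positive measure $\mu$ on $\mathbb R$, put
$$E(\mu)=\iint k(y-y')\,d\mu(y)\,d\mu(y').$$
Then $E(\mu)\ge0$. If $\mu$ is supported in $[-3,3]$, then $E(\mu)\gtrsim\delta^2\mu(\mathbb R)^2$.

*Proof.* By scaling, $\sqrt{|y|}=c\int_0^\infty(1-\cos y\xi)\,\xi^{-3/2}\,d\xi$ for an absolute constant $c>0$. Hence
$$k(y)=2c\int_0^\infty\cos(y\xi)\,\frac{1-\cos\delta\xi}{\xi^{3/2}}\,d\xi,$$
and so
$$E(\mu)=2c\int_0^\infty\Big|\int e^{iy\xi}\,d\mu(y)\Big|^2\,\frac{1-\cos\delta\xi}{\xi^{3/2}}\,d\xi\ \ge\ 0.$$
Suppose $\mu$ is supported in $[-3,3]$ and $0<\xi\le1/3$. Then the inner integral has real part at least $\mu(\mathbb R)\cos 1$, and $1-\cos\delta\xi\ge\delta^2\xi^2/4$. Integrating over these $\xi$ proves the second claim. ∎

**Lemma 4 (the sign lemma).** Let $a\neq b$ be real numbers. Let $h$ be a nonconstant affine function with $|h(a)|>\delta$ and $|h(b)|>\delta$. Then
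$$\int_{\mathbb R}\frac{k(h(x))}{\sqrt{|x-a|\,|x-b|}}\,dx\le0.$$

*Proof.* **Step 1: an identity for cubics.** Let $p$ be a monic cubic with real roots $e_1<e_2<e_3$. The roots cut $\mathbb R$ into four intervals. Let $J_1,J_2,J_3,J_4$ be the integrals of $|p|^{-1/2}$ over these intervals, from left to right. They are finite, and we claim that
$$J_1=J_3,\qquad J_2=J_4. \tag{4}$$
Translate so that $e_2=0$, and put $\lambda=e_1e_3<0$. Then $p(\lambda/x)=\lambda^2p(x)/x^4$, so the substitution $x\mapsto\lambda/x$ preserves the measure $|p(x)|^{-1/2}dx$. It maps $(-\infty,e_1)$ onto $(0,e_3)$, and $(e_1,0)$ onto $(e_3,\infty)$. This proves (4).

**Step 2: a monotone function.** By symmetry, assume $a<b$. For $s\notin\{a,b\}$ define
$$F(s)=\int_{\mathbb R}\frac{\operatorname{sgn}(s-x)}{\sqrt{|(x-a)(x-b)(x-s)|}}\,dx.$$
Apply (4) to the cubic with roots $a,b,s$. According to the position of $s$, we obtain
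$$
\begin{aligned}
s<a:&\quad F(s)=J_1-J_2-J_3-J_4=-2\int_b^\infty\frac{dx}{\sqrt{(x-a)(x-b)(x-s)}},\\
a<s<b:&\quad F(s)=J_1+J_2-J_3-J_4=0,\\
b<s:&\quad F(s)=J_1+J_2+J_3-J_4=2\int_{-\infty}^a\frac{dx}{\sqrt{(a-x)(b-x)(s-x)}}.
\end{aligned}
$$
These formulas show that $F$ is nonincreasing on each of the three intervals.

**Step 3: conclusion.** Write $h(x)=m(x-t)$ and $r=\delta/|m|$. The hypothesis says that $[t-r,t+r]$ contains neither $a$ nor $b$. Thus $F$ is nonincreasing on $[t-r,t+r]$. Also,
$$
\begin{aligned}
k(h(x))&=\sqrt{|m|}\,\Big(\sqrt{|t+r-x|}+\sqrt{|t-r-x|}-2\sqrt{|t-x|}\Big)\\
&=\frac{\sqrt{|m|}}2\left(\int_t^{t+r}-\int_{t-r}^t\right)\frac{\operatorname{sgn}(s-x)}{\sqrt{|s-x|}}\,ds.
\end{aligned}
$$
Divide by $\sqrt{|x-a||x-b|}$ and integrate in $x$. Fubini's theorem applies because $\int|(x-a)(x-b)(x-s)|^{-1/2}dx$ is bounded for $s\in[t-r,t+r]$. The integral in the lemma therefore equals
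$$\frac{\sqrt{|m|}}2\left(\int_t^{t+r}F(s)\,ds-\int_{t-r}^tF(s)\,ds\right)\le0.\qquad∎$$

## 3. Proof of Theorem 2

With the weights $|x-x_i|^{-1/2}$, the diagonal terms would diverge logarithmically at $x_i$ and at infinity. To prevent this, we average each $x_i$ and each slope over an interval of length $\delta$.

Let $u,u',v,v'$ be independent and uniform on $[0,1]$, and put
$$w_i(x)=\mathbb E\,|x-x_i-\delta u|^{-1/2}.$$
Then
$$w_i(x)\ge\tfrac12\quad\text{for }x\in[0,1],\qquad\qquad w_i(x)^2\lesssim\frac1{|x-x_i|+\delta}\quad\text{for }x\in\mathbb R. \tag{5}$$
The first bound holds because $|x-x_i-\delta u|\le3/2$ for $x\in[0,1]$. For the second, if $|x-x_i|\ge2\delta$, use $|x-x_i-\delta u|\ge|x-x_i|/2$. Otherwise, $w_i(x)\le\delta^{-1}\int_{-3\delta}^{3\delta}|z|^{-1/2}dz\lesssim\delta^{-1/2}$.

For all $i,j$, including $i=j$, define
$$h_{ij}(x)=\big(\ell_i(x)+\delta vx\big)-\big(\ell_j(x)+\delta v'x\big),$$
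$$G_{ij}=\int_{\mathbb R}w_i(x)\,w_j(x)\;\mathbb E\,k(h_{ij}(x))\,dx.$$

**(a) Every $G_{ij}$ is at most $O(\sqrt\delta\log(1/\delta))$.**

For fixed $x\ne0$ and $v'$, the condition $|h_{ij}(x)|<\delta$ confines $v$ to an interval of length $2/|x|$. Writing $k_+=\max(k,0)$, we get from (3) that
$$\mathbb E\,k_+(h_{ij}(x))\le2\sqrt\delta\,\min(1,2/|x|).$$
Now use $w_iw_j\le w_i^2+w_j^2$ and (5), and split the integral at $|x|=2$:
$$
\int_{\mathbb R} w_iw_j\,\mathbb E\,k_+(h_{ij})\,dx
\lesssim\sqrt\delta\left(\int_{-3}^{3}\frac{dz}{|z|+\delta}+\int_{|x|>2}\frac{dx}{x^2}\right)
\lesssim\sqrt\delta\log(1/\delta).
$$
This proves (a). Since the positive parts are integrable, each $G_{ij}$ is well defined in $[-\infty,\infty)$, and the interchanges of sums, expectations and integrals below are valid.

**(b) If $i\ne j$, then $G_{ij}\le0$.**

Put $a=x_i+\delta u$ and $b=x_j+\delta u'$. By independence,
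$$G_{ij}=\mathbb E\int_{\mathbb R}\frac{k(h_{ij}(x))}{\sqrt{|x-a|\,|x-b|}}\,dx.$$
Almost surely, $a\ne b$ and $h_{ij}$ is nonconstant. The slope of $\ell_i-\ell_j$ has absolute value at most $2$, and $0\le a\le3/2$. So (2) gives
$$|h_{ij}(a)|\ge|\ell_i(x_i)-\ell_j(x_i)|-2\delta-\tfrac32\delta>\delta.$$
In the same way, (2) with $i$ and $j$ exchanged gives $|h_{ij}(b)|>\delta$. Lemma 4 now proves (b).

**(c) We have $\sum_{i,j}G_{ij}\gtrsim\delta^2N^2$.**

Let $\nu_{i,x}$ be the probability distribution of $\ell_i(x)+\delta vx$, and let $\mu_x=\sum_iw_i(x)\,\nu_{i,x}$. By the definitions,
$$\sum_{i,j}G_{ij}=\int_{\mathbb R}E(\mu_x)\,dx.$$
The integrand is nonnegative by Lemma 3. For $x\in[0,1]$, the measure $\mu_x$ is supported in $[-3,3]$, and its mass is at least $N/2$ by (5). For these $x$, Lemma 3 gives $E(\mu_x)\gtrsim\delta^2N^2$. This proves (c).

Combining (c), (b) and (a), we get
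$$\delta^2N^2\ \lesssim\ \sum_{i,j}G_{ij}\ \le\ \sum_iG_{ii}\ \lesssim\ N\sqrt\delta\,\log(1/\delta).$$
Hence $N\lesssim\delta^{-3/2}\log(1/\delta)$. ∎

## 4. Proof of Theorem 1

We may assume that $n$ is large. Divide the unit square into $\lfloor\sqrt n/2\rfloor^2\le n/4$ equal square cells, each of side at most $3/\sqrt n$. Assign boundary points to adjacent cells arbitrarily. Pair up the given points within each cell, leaving at most one point per cell unpaired. This produces at least $n/4$ disjoint pairs.

After exchanging the coordinate axes if necessary, $N\ge n/8$ of these pairs span lines with slope in $[-1,1]$. Call these pairs $\{p_i,q_i\}$, and write their lines as $y=\ell_i(x)$. Let $x_i$ and $x_i'$ be the first coordinates of $p_i$ and $q_i$. For $i\ne j$, the points $p_i,p_j,q_j$ are distinct, and
$$
\operatorname{Area}(p_ip_jq_j)=\tfrac12\,|x_j-x_j'|\,|\ell_i(x_i)-\ell_j(x_i)|
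\le\frac{3}{2\sqrt n}\,|\ell_i(x_i)-\ell_j(x_i)|. \tag{6}
$$

Let $C$ be the implied constant in Theorem 2. Fix $A\ge1$ with $CA^{-3/2}<1/8$, and set
$$\delta=A\left(\frac{\log n}{n}\right)^{2/3}.$$
For large $n$ we have $1/n\le\delta\le1/2$, and so
$$C\delta^{-3/2}\log(1/\delta)\le CA^{-3/2}n<N.$$
By Theorem 2, condition (2) must fail for some $i\ne j$. For this pair, (6) gives
$$\operatorname{Area}(p_ip_jq_j)\le\frac{15\,\delta}{2\sqrt n}=\frac{15A}{2}\,n^{-7/6}(\log n)^{2/3}.$$
This proves Theorem 1. In particular, $\Delta(n)\le n^{-8/7-1/2000}$ for all sufficiently large $n$. ∎

## References

These are cited for history and credit only. No result from them is used in the proofs.

1. A. Cohen, C. Pohoata and D. Zakharov, *A new upper bound for the Heilbronn triangle problem*, arXiv:2305.18253 (2023).
2. A. Cohen, C. Pohoata and D. Zakharov, *Lower bounds for incidences*, Inventiones Mathematicae (2025).
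3. P. Delsarte, *An algebraic approach to the association schemes of coding theory*, Philips Research Reports Supplements 10 (1973).
4. J. Komlós, J. Pintz and E. Szemerédi, *On Heilbronn's triangle problem*, Journal of the London Mathematical Society (2) 24 (1981).
5. K. F. Roth, *Developments in Heilbronn's triangle problem*, Advances in Mathematics 22 (1976).
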